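\documentclass[reqno,11pt]{amsbook}
\usepackage{amsmath,amssymb}
\numberwithin{section}{chapter}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{parraf}[thm]{}
\theoremstyle{remark}
\newtheorem{ques}{Question}
\numberwithin{equation}{thm}

\newcommand{\FX}{\mathfrak X}
\newcommand{\FE}{\mathfrak E}
\newcommand{\FP}{\mathfrak P}
\newcommand{\FS}{\mathfrak S}
\newcommand{\FU}{\mathfrak U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
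\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\HB}{\widehat B}
\newcommand{\HC}{\widehat C}
\newcommand{\om}{\widehat\Omega}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\h}{H}

\begin{document}
\frontmatter
\title{Algebraization of smooth formal schemes with semipositive normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth formal scheme over a field is locally the completion of a smooth variety. We study when it is globally a completion, in characteristic zero. Suppose that the formal scheme is polarized and that its reduction is a smooth projective divisor, whose normal bundle $N$ is nef or has no fixed components. We prove that if $N^2$ is not numerically zero, then the field of meromorphic functions has maximal transcendence degree. Moreover, the formal scheme is algebraizable away from the formal divisors on which $N$ is numerically trivial. If $N$ is nef and $N^3$ is not numerically zero, the polarization exists automatically. This extends the classical case of an ample normal bundle. The proof has two ingredients. The first converts cohomological obstructions into formal divisors by iterating Bogomolov's instability theorem. The second is a criterion valid for every smooth formal scheme: a linear system that is immersive in codimension one, and has an image of the same dimension, exhibits it as the completion of a smooth Deligne--Mumford stack.
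\end{abstract}

\maketitle
\tableofcontents

\chapter*{Introduction}

This work concerns the global structure of smooth formal schemes. Their local structure was determined by Alonso, Jerem\'{\i}as and P\'erez \cite{AJP}: near each point, a smooth morphism is a completion followed by an adic smooth morphism. Over a field, therefore, every smooth formal scheme is glued from completions of smooth varieties. The gluing maps are power series, and in general the result is not a completion of anything algebraic. We give conditions under which it is.

\section*{Background and earlier work}

The algebraization problem, recalled in the introduction of \cite{AJP}, has three classical answers when the reduction is a divisor $D$. They correspond to the sign of the normal bundle $N$. For a formal family over a complete base, where $N$ is trivial, Grothendieck's theorem asks only for a polarization \cite[III, (5.4.5)]{EGA}. The case of negative $N$ belongs to Artin's theory of formal modifications \cite{Ar}. If $N$ is ample and $\dim D\ge2$, every thickening is algebraic. The analytic form of this last fact comes from the filling theorems of Rossi \cite{Ro} and Andreotti--Siu \cite{AS}. The formal one follows from the finiteness of $\h^1$ proved by Hartshorne \cite{Ha}. For the related question of finite determinacy see Gieseker \cite{Gi}.

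Positivity alone is not enough. Non algebraizable smooth formal schemes go back to Hironaka and Matsumura \cite[\S5]{HM}. Falla Luza and Loray \cite{FL} found thickenings of rational curves with positive normal bundle on which every meromorphic function is constant. Falla Luza, Loray and Pereira \cite{FLP} constructed such germs along manifolds of any dimension, with ample normal bundle and codimension at least that dimension.

We treat divisors whose normal bundle is only semipositive. Both steps of the proof for ample $N$ then break down. The groups $\h^1$ that obstruct the extension of sections may have infinite dimension. Furthermore, if $N$ has base points, the sections that one does construct need not define a morphism. We have not found the results below in the literature.

\section*{Results and plan}

Let $\FX$ be a smooth formal scheme of dimension $n\ge3$ over an algebraically closed field of characteristic zero. Assume that its reduction is a smooth projective Cartier divisor $D$, and that some invertible sheaf on $\FX$ restricts to an ample sheaf $H$ on $D$. Call an invertible sheaf \emph{mobile} if it is generated by global sections outside a subset of codimension at least two. The main result, Theorem \ref{main}, reads as follows.

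\medskip
\noindent\emph{Suppose that $N$ is nef, or mobile, or a tensor product of two such sheaves, and that $N^2H^{n-3}>0$. Then the field of meromorphic functions of $\FX$ has transcendence degree $n$. Moreover, $\FX$ is algebraizable outside the finitely many prime divisors of $D$ that occur in the trace of a formal divisor on which $N$ has degree zero. If $N$ is nef and there is no such formal divisor, then $\FX$ is the completion of a smooth projective variety.}
\medskip

For nef $N$ with $N^3H^{n-4}>0$, the polarization need not be assumed (Corollary \ref{nef}). The hypotheses then involve only the pair $(D,N)$. Example \ref{exone} shows that the condition on $N^2$ cannot be dropped. Example \ref{exarc} shows that the exceptional divisors cannot be ignored.

Chapter 1 fixes the language. Chapter 2 deals with base points. There we prove that algebraizability can be tested in codimension one (Theorem \ref{criterion}). No properness or positivity is required, and the reduction may be singular and of any codimension. The charts are obtained by approximation, in the tradition of Artin and Elkik \cite{El}, from Popescu's theorem. The additional observation is that the error in the approximation is a vector field defined outside codimension two. It therefore extends, and can be absorbed in a change of coordinates.

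Chapter 3 deals with the infinite obstruction groups. We show that every class vanishing to high order along $D$ is killed by allowing poles on a formal divisor of degree zero (Theorem \ref{splitting}). On $D$ itself this is Reider's way of using Bogomolov's inequality \cite{Re}. We carry it through all the infinitesimal neighborhoods with Langton's elementary modifications \cite{Lan}. Chapter 4 combines the two results.

The existence theorem is confined to codimension one. We do not settle the case of an ample normal bundle of higher rank, in the range not covered by the examples of \cite{FLP}. This and two other questions are recorded at the end.

\section*{Terminology}

Smooth and \'etale morphisms of formal schemes are those of \cite{AJP}. They are of pseudo finite type and need not be adic. In the definition of an algebraizable formal scheme we allow the ambient object to be a Deligne--Mumford stack, possibly non separated. Example \ref{exstack} shows that the criterion of Chapter 2 is false for schemes. Whenever we obtain a quasi-projective or projective variety, we say so.

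\mainmatter

\chapter{Smooth formal schemes}

This chapter collects the facts about smooth formal schemes that will be used, and introduces two conditions on linear systems. Throughout, $k$ is an algebraically closed field of characteristic zero.

\section{Algebraizable formal schemes}

\begin{parraf}\label{conv}
By a \emph{smooth formal scheme} we mean a connected noetherian formal scheme $\FX$ that is smooth over $k$. Its dimension $n$ is the rank of $\om^1_{\FX/k}$. Its \emph{reduction} is the scheme defined by the largest ideal of definition.

Let $\spf A\subset\FX$ be a connected affine open subset. The maximal ideals of $A$ are open, and the corresponding complete local rings are power series rings in $n$ variables. Thus $A$ is a regular domain of dimension $n$. Restriction between connected affine open subsets is flat, hence injective. It follows that a section of a locally free sheaf vanishes if it vanishes on a nonempty open subset. It also follows that the meromorphic functions on $\FX$ form a field $K(\FX)$.

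A reflexive coherent sheaf of rank one on $\FX$ is invertible. Applying this to ideals of denominators, we see that any finitely many elements of $K(\FX)$ are quotients of sections of a single invertible sheaf.
\end{parraf}

\begin{parraf}\label{facts}
We use three results of \cite{AJP}.
\begin{enumerate}
\item A morphism from an affine noetherian formal $k$-scheme to $\FX$ extends to every square zero thickening of its source (Chapter 2, \S4).
\item If $\spf(A)$ and $\spf(A/J)$ are smooth, then the map $J/J^2\to\om^1_{A/k}\otimes A/J$ is split injective, with cokernel $\om^1_{(A/J)/k}$ (Chapter 2, \S5).
\item An \'etale morphism that induces a closed immersion of reductions is a completion morphism. If it induces an isomorphism of reductions, it is an isomorphism (Chapter 3, \S4).
\end{enumerate}
\end{parraf}

\begin{defn}
A smooth formal scheme with reduction $Y$ is \emph{algebraizable} if it is isomorphic to $X_{/Y}$, for some closed immersion of $Y$ in a smooth Deligne--Mumford stack $X$ of finite type over $k$.
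\end{defn}

\begin{lem}\label{envelope}
If $\FX$ has a formally \'etale morphism to a smooth Deligne--Mumford stack $\CS$ of finite type, then $\FX$ is algebraizable.
\end{lem}

\begin{proof}
The morphism from the reduction $Y$ to $\CS$ is unramified. By Rydh's theorem \cite{Ry}, every unramified morphism of algebraic stacks is a closed immersion followed by an \'etale morphism. Let $Y\to X\to\CS$ be this factorization, and replace $X$ by a quasi-compact neighborhood of $Y$. Since $X\to\CS$ is \'etale, $Y\to X$ extends to a morphism $\FX\to X$ over $\CS$. The induced morphism $\FX\to X_{/Y}$ is \'etale and is the identity on $Y$. It is an isomorphism by \ref{facts}(3).
\end{proof}

\section{Linear systems}

\begin{defn}
A \emph{linear system} on $\FX$ is a nonzero finite dimensional subspace $W\subset\h^0(\FX,\CL)$, where $\CL$ is invertible. It generates a graded domain
\[
R(W)\subset\bigoplus_{m\ge0}\h^0(\FX,\CL^m).
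\]
We call $W$ \emph{algebraic} if $\dim R(W)\le n+1$.

A trivialization of $\CL$ on an affine open subset $\spf A$ gives the jet map
\begin{equation}\label{jet}
W\otimes_kA\longrightarrow\om^1_{A/k}\oplus A,\qquad s\otimes1\longmapsto(ds,s).
\end{equation}
A change of trivialization changes it by an automorphism of the target. We call $W$ \emph{immersive at a point} of $\FX$ if \eqref{jet} is surjective there. We call it \emph{immersive in codimension one} if, for all such $A$, the map \eqref{jet} is surjective at every prime ideal of $A$ of height at most one.
\end{defn}

The prime ideals in the last condition need not be open. The condition thus concerns all the formal divisors of $\FX$.

\begin{lem}\label{codim}
Suppose that the reduction $D$ of $\FX$ is a smooth Cartier divisor. If $W$ is immersive outside a closed subset of codimension at least two in $D$, then it is immersive in codimension one.
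\end{lem}

\begin{proof}
Otherwise the support of the cokernel of \eqref{jet} contains a prime divisor of $\spec A$. This divisor meets $D$, which contains every closed point of $\spec A$. Being locally principal, it meets $D$ in a subset of codimension at most one in $D$. The system is not immersive at any point of that subset.
\end{proof}

\chapter{A criterion in codimension one}

In this chapter $\FX$ is any smooth formal scheme of dimension $n$, and $W\subset\h^0(\FX,\CL)$ is an algebraic linear system that is immersive in codimension one. In the first section we find local algebraic models in which the sections of $W$ become regular functions. In the second we glue them.

\section{Algebraic charts}

\begin{propo}\label{charts}
Every point of $\FX$ has a connected affine neighborhood $\spf A$ with the following property. The ring $A$ is the completion along an ideal of a smooth $k$-domain $C\subset A$ of dimension $n$, and $W\subset C$ for a suitable trivialization of $\CL$.
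\end{propo}

\begin{proof}
Start with a connected affine neighborhood $\spf A$ on which $\CL$ is trivial. Let $\fa$ be the largest ideal of definition of $A$, and put $R=R(W)$. The trivialization gives a homomorphism $R\to A$.

\emph{Step 1. Derivations of $R$.} The differential and the Euler derivation of $R$ define a map
\[
\alpha\colon\Omega^1_{R/k}\otimes_RA\longrightarrow\om^1_{A/k}\oplus A,\qquad
ds\longmapsto(ds,s)\quad(s\in W).
\]
It has the same cokernel as \eqref{jet}, so this cokernel is supported in codimension at least two.

Let $K_0$ be the function field of $\proj R$. No nonzero homogeneous element of $R$ maps to zero in $A$, and inverting these elements turns $R$ into $K_0[s,s^{-1}]$. The source of $\alpha$ therefore has rank $\dim R\le n+1$. It follows that $\dim R=n+1$ and that $\Ker\alpha$ is a torsion module. Since $A$ is regular, we conclude that
\begin{equation}\label{hartogs}
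\Hom_A(\alpha,P)\ \text{ is bijective for every finite free $A$-module $P$.}
\end{equation}

\emph{Step 2. A model of larger dimension.} Popescu's theorem \cite{Po} says that a regular $k$-algebra is a filtered colimit of smooth $k$-algebras. Hence $R\to A$ factors through a smooth $k$-algebra $B$ that maps onto $A/\fa^2$. Write $\tilde s\in B$ for the image of $s\in W$. Let $\fb\subset B$ be the inverse image of $\fa$, and let $\HB$ be the $\fb$-adic completion. The map $\HB\to A$ is surjective, with kernel $J\subset\fb\HB$.

By \ref{facts}(2), the module $J/J^2$ is projective. Invert a suitable element of $B$, and shrink $\spf A$ accordingly around the given point. We may then assume that $J=(g_1,\dots,g_c)$, where the $g_i$ give a basis of $J/J^2$, and that $\spf A$ is still connected. As $\HB$ and $A$ are regular, every $J^m/J^{m+1}$ is a free $A$-module.

\emph{Step 3. A retraction.} We construct a continuous section $\rho\colon A\to\HB$ and a unit $u\in1+J$ such that
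\begin{equation}\label{retraction}
\tilde s=u\,\rho(s)\qquad\text{for all }s\in W.
\end{equation}
Modulo $J$, take the identity and $u=1$. Suppose that $\rho$ and $u$ have been found modulo $J^m$. By \ref{facts}(1) they lift to some $\rho'$ and $u'$ modulo $J^{m+1}$.

The relations of $R$ are homogeneous, so $s\mapsto u'\rho'(s)$ defines a homomorphism $R\to\HB/J^{m+1}$. Modulo $J^m$ it agrees with the homomorphism $s\mapsto\tilde s$. Their difference is thus a derivation of $R$ with values in $P=J^m/J^{m+1}$. By \eqref{hartogs}, there are a linear map $\theta\colon\om^1_{A/k}\to P$ and an element $p\in P$ with
\[
\tilde s-u'\rho'(s)=\theta(ds)+sp\qquad(s\in W).
\]
Then $\rho'+\theta d$ and $u'+p$ satisfy \eqref{retraction} modulo $J^{m+1}$. The ring $\HB$ is $J$-adically complete, so we may pass to the limit. The limit is continuous because $\rho(\fa)\subset\fb\HB$.

\emph{Step 4. A transversal.} Choose $h_i\in B$ congruent to $g_i$ modulo $\fb^2\HB$, and put $C=B/(h_1,\dots,h_c)$. The differentials $dh_i$ and $dg_i$ agree along $V(\fb)$. By \ref{facts}(2), $C$ is smooth of dimension $n$ along this connected set. After inverting an element of $1+\fb$, it becomes a smooth domain. Its completion satisfies
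\[
\HC/\fb^2\HC=\HB/(J+\fb^2\HB)=A/\fa^2.
\]
The composite $\psi\colon A\xrightarrow{\rho}\HB\to\HC$ induces the identity of $A/\fa^2$, so it is surjective. It is injective because $A$ is a domain and both rings have dimension $n$. It maps $\fa$ onto $\fb\HC$.

Identify $A$ with $\HC$ by $\psi$. By \eqref{retraction}, multiplication by the image of $u$ carries $W$ into $C$. This is the required change of trivialization.
\end{proof}

\section{Gluing of charts}

Recall that a morphism of noetherian schemes is \emph{regular} if it is flat with geometrically regular fibers. \'Etale morphisms are regular. So is $\spec\HC\to\spec C$ when $C$ is of finite type over $k$, because $C$ is excellent.

\begin{lem}\label{etale}
Let $p\colon Z\to T$ be a dominant, generically finite morphism of affine varieties, with $Z$ normal. Let $V$ be an integral noetherian scheme, and let $g\colon V\to Z$ be a morphism such that $pg$ is regular. Then $p$ is \'etale at the points of $g(V)$.
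\end{lem}

\begin{proof}
The scheme $V\times_TZ$ is normal, being regular over $Z$. By flatness, its generic points are the points of its generic fiber over $V$, which is finite. The section defined by $g$ is a closed immersion, and its image contains one of these points. The image is therefore an irreducible component, and by normality a connected component. So $V\times_TZ\to V$ is \'etale along the section. This property descends along the flat morphism $V\to T$.
\end{proof}

\begin{thm}\label{criterion}
Let $\FX$ be a smooth formal scheme. If $\FX$ carries an algebraic linear system that is immersive in codimension one, then $\FX$ is algebraizable.
\end{thm}

\begin{proof}
Cover $\FX$ by finitely many charts $\FU_a=\spf\HC_a$ as in Proposition \ref{charts}, and put $T_a=\spec C_a$. The function field $K_a$ of $T_a$ contains the field $K_0\subset K(\FX)$ generated by the quotients of elements of $W$. Both have transcendence degree $n$, so $K_a$ is finite over $K_0$.

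The algebra $K_a\otimes_{K_0}K_b$ is a finite product of fields. Let $Z_{ab}$ be the normalization of $T_a\times T_b$ in it. This is a disjoint union of normal affine varieties, each dominant and generically finite over both $T_a$ and $T_b$. Let $R_{ab}\subset Z_{ab}$ be the open subset on which both projections are \'etale. The following property holds.

\begin{quote}
$(*)$ Let $V$ be a normal integral noetherian scheme with dominant morphisms to $T_a$ and $T_b$. Suppose that they induce the same embedding of $K_0$ in the function field of $V$. Then $V\to T_a\times T_b$ lifts uniquely to $Z_{ab}$. If both morphisms are regular, the lifting factors through $R_{ab}$.
\end{quote}

\noindent The first assertion is the universal property of normalization, and the second is Lemma \ref{etale}.

Put $T=\coprod T_a$ and $R=\coprod R_{ab}$. Apply $(*)$ to the components of $T$, of $R$ and of $R\times_TR$. We obtain an identity, an inverse and a composition for $R\rightrightarrows T$, and uniqueness gives the groupoid axioms. This is an \'etale groupoid of schemes of finite type. Its quotient $\CS=[T/R]$ is a smooth Deligne--Mumford stack of finite type.

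Now cover $\FU_a\cap\FU_b$ by connected open subsets $\spf A$ that are principal in both charts. The ring $A$ is a completion of a localization of $C_a$, and also of one of $C_b$. The two embeddings of $K_0$ are both given by restriction of meromorphic functions. Hence $(*)$ gives a morphism $\spec A\to R_{ab}$. By uniqueness, these morphisms glue to $\FU_a\cap\FU_b\to R_{ab}$ and satisfy the cocycle condition.

The completion morphisms $\FU_a\to T_a$ thus define a morphism $\FX\to\CS$. It is formally \'etale, and Lemma \ref{envelope} applies.
\end{proof}

\begin{cor}\label{quasiproj}
Suppose that an algebraic linear system $W$ is immersive at every point of $\FX$, and that it defines an immersion of the reduction $Y$ in projective space. Then $\FX$ is the completion of a smooth quasi-projective variety. If $Y$ is projective, the variety can be chosen projective.
\end{cor}

\begin{proof}
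Let $X$ be the normalization of $\proj R(W)$. Shrink each $T_a$ around the reduction of $\FU_a$. Then $W$ defines an unramified dominant morphism $T_a\to\proj R(W)$. Its lifting $T_a\to X$ is \'etale, because it is unramified and dominant and $X$ is normal \cite[IV, (18.10.1)]{EGA}.

The morphisms $\FU_a\to X$ agree on overlaps, since they induce the same map on $K_0$. They give an \'etale morphism from $\FX$ to the smooth locus of $X$, which is an immersion on $Y$. Shrink the smooth locus so that $Y$ is closed in it, and apply \ref{facts}(3). If $Y$ is projective, it is closed in $X$, and we may instead resolve the singularities of $X$ without changing its smooth locus.
\end{proof}

\begin{ex}\label{exstack}
The stack in Theorem \ref{criterion} cannot always be a scheme. Let $\FP$ be the completion of $\PP^2$ along a smooth cubic. Let $\FP'\to\FP$ be a connected \'etale double cover, with involution $\tau$ (compare \cite[\S5]{HM}). Let $\FX$ be the quotient of $\FP'\times\spf k[[u,v]]$ by the free involution $(\tau,-1)$. The products of the linear forms of $\PP^2$ with $1,u^2,uv,v^2$ span an algebraic linear system on $\FX$. The cokernel of its jet map is supported on $u=v=0$.

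We claim that the involution $\iota=(1,-1)$ of $\FX$ acts trivially on $K(\FX)$. Otherwise some nonzero $f$ has $\iota f=-f$, and the initial form of $f$ in $(u,v)$ has odd degree. Evaluating it at a general vector gives a nonzero $g\in K(\FP')$ with $\tau g=-g$. Then $g^2$ lies in $K(\FP)$, which equals $k(\PP^2)$ by \cite[Theorem 3.3]{HM}. Every plane curve meets the cubic, so the divisor of $g^2$ is even. Hence $g^2$ is a square in $k(\PP^2)$, which contradicts $\tau g=-g$.

If $\FX$ were the completion of a smooth scheme, the local rings of that scheme would lie in $K(\FX)$ and be dense in the complete local rings of $\FX$. Then $\iota$ would be the identity, which it is not.
\end{ex}

\chapter{Cohomology along a divisor}

We now turn to the construction of linear systems. The first section contains the numerical arguments, which take place on the reduction. The second applies them to all the infinitesimal neighborhoods in turn.

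\section{Null divisors}

\begin{parraf}\label{setting}
From now on the reduction of $\FX$ is a smooth projective Cartier divisor $D$ of dimension $d=n-1\ge2$. Put $\CI=\CO_\FX(-D)$ and $N=\CO_\FX(D)|_D$. Fix an ample sheaf $H$ on $D$, and write
\[
\alpha\cdot\beta=\alpha\beta H^{d-2}
\]
for divisor classes $\alpha,\beta$ on $D$. By the Hodge index theorem, this form is nondegenerate on the real N\'eron--Severi space and has exactly one positive direction. In this chapter we assume that
\begin{equation}\label{positive}
N\cdot N>0,\qquad N\cdot E\ge0\quad\text{for every prime divisor }E\subset D.
\end{equation}
Then $N\cdot H>0$, and the form is negative definite on $N^\perp$. Moreover, if $\alpha\cdot\alpha>0$, the numbers $\alpha\cdot H$ and $\alpha\cdot N$ are nonzero and have the same sign.

An effective divisor $G$ on $D$, possibly zero, is called \emph{null} if $N\cdot G=0$. This happens exactly when all its components are null.
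\end{parraf}

\begin{lem}\label{null}
There are only finitely many null prime divisors. For each divisor class $A$, only finitely many null divisors $G$ satisfy $-G\cdot G\le A\cdot G$.
\end{lem}

\begin{proof}
A relation among the classes of null prime divisors can be written as $G_1\equiv G_2$, where $G_1$ and $G_2$ are null and have no common component. Then $G_1\cdot G_1=G_1\cdot G_2\ge0$. Since $G_1\in N^\perp$, we get $G_1\equiv0$, and so $G_1=G_2=0$. The null prime divisors are thus linearly independent. They form a basis of a negative definite lattice, and the inequality defines a bounded subset of it.
\end{proof}

The next estimate is the one used by Hartshorne \cite{Ha} and Bost \cite{Bo}.

\begin{lem}\label{growth}
Every linear system on $\FX$ is algebraic. The transcendence degree of $K(\FX)$ is at most $n$.
\end{lem}

\begin{proof}
Let $\CL$ be invertible, with restriction $L$ to $D$. The $\CI$-adic filtration gives
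\[
h^0(\FX,\CL^m)\le\sum_{j\ge0}h^0(D,L^m\otimes N^{-j}).
\]
The terms with $j>m(L\cdot H)/(N\cdot H)$ vanish. The others are $O(m^d)$, uniformly in $j$. Hence $h^0(\FX,\CL^m)=O(m^n)$, which proves the first assertion. The second follows from it and \ref{conv}.
\end{proof}

A nonzero coherent ideal of $\CO_D$ is the product of an invertible ideal $\CO_D(-G)$ and an ideal of codimension at least two. We call $G$ its \emph{divisor}.

We shall use Bogomolov's inequality in the following form \cite[Theorem 7.3.1]{HL}. A torsion free sheaf of rank two on $D$ with $(c_1^2-4c_2)H^{d-2}>0$ has a saturated subsheaf of rank one and of strictly larger $H$-slope.

\begin{propo}\label{reider}
For each divisor class $A$ on $D$ there is an integer $j_0>0$ with the following property. Let $j\ge j_0$, and let $\CV$ be a torsion free sheaf of rank two with
\[
c_1(\CV)=A-jN,\qquad c_2(\CV)H^{d-2}=0.
\]
Let $\varphi\colon\CV\to\CO_D$ be a nonzero map whose image has null divisor. Then $\CV$ has a saturated subsheaf $\CF$ of rank one on which $\varphi$ is injective, and the divisor $G$ of $\varphi(\CF)$ is null and satisfies $-G\cdot G\le A\cdot G$.
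\end{propo}

\begin{proof}
Write $A=aN+A'$ with $A'\in N^\perp$, and put $B=jN-A$. Choose $j_0$ so that, for all $j\ge j_0$,
\[
B\cdot B>0,\qquad j-a>-\tfrac12A'\cdot A'.
\]
In particular $B\cdot N>0$.

Suppose that $\CV$ is an extension of two torsion free sheaves of rank one, with first Chern classes $-G$ and $G-B$ in either order. A torsion free sheaf of rank one has $c_2H^{d-2}\ge0$. Hence $0\ge(-G)\cdot(G-B)$, that is,
\begin{equation}\label{chern}
B\cdot G\le G\cdot G.
\end{equation}
It follows that $(B-2G)\cdot(B-2G)\ge B\cdot B>0$. So $B-2G$ has the same sign against $H$ as against $N$.

Apply this first to the kernel and the image of $\varphi$. The divisor $G_0$ of the image is null, so $(B-2G_0)\cdot N>0$, and therefore $(B-2G_0)\cdot H>0$. This says that $\Ker\varphi$ has smaller slope than $\CV$. Bogomolov's inequality gives a saturated subsheaf $\CF$ of rank one and larger slope. It cannot lie in $\Ker\varphi$, so $\varphi$ is injective on it.

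Let $G$ be the divisor of $\varphi(\CF)$. It satisfies \eqref{chern}. The slope inequality says that $(B-2G)\cdot H>0$, and so $(B-2G)\cdot N>0$. Write $G=gN+G'$ with $G'\in N^\perp$. We have $0\le2g<j-a$, and \eqref{chern} gives
\[
\frac{j-a}2\,N\cdot G\le(j-a-g)\,N\cdot G\le G'\cdot G'+A'\cdot G'\le-\frac14A'\cdot A'.
\]
The last inequality holds because $G'+A'/2\in N^\perp$. By the choice of $j_0$, the nonnegative integer $N\cdot G$ is less than one. So $G$ is null, and \eqref{chern} becomes $-G\cdot G\le A\cdot G$.
\end{proof}

\section{Splitting of extensions}

\begin{defn}
A \emph{null formal divisor} is an effective Cartier divisor $\FE$ on $\FX$, possibly zero, that does not contain $D$ and whose trace $\FE|_D$ is null. We denote by $\Sigma\subset D$ the union of the supports of all these traces.
\end{defn}

By Lemma \ref{null}, $\Sigma$ is a finite union of null prime divisors. Sums of null formal divisors are null, so these divisors form a directed set.

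\begin{thm}\label{splitting}
Assume \eqref{positive}, and let $\CA$ be an invertible sheaf on $\FX$. There is an integer $j_0>0$ such that every class in $\h^1(\FX,\CA(-j_0D))$ maps to zero in $\h^1(\FX,\CA(\FE-j_0D))$ for some null formal divisor $\FE$.
\end{thm}

\begin{proof}
Take $j_0$ from Proposition \ref{reider} for $A=\CA|_D$, and put $\CK=\CA(-j_0D)$. The class defines an extension
\[
0\longrightarrow\CK\longrightarrow\CG_0\longrightarrow\CO_\FX\longrightarrow0.
\]
We have to lift the inclusion $\CO_\FX(-\FE)\subset\CO_\FX$ to $\CG_0$, for some null formal divisor $\FE$.

\emph{Step 1. Elementary modifications.} We construct coherent subsheaves $\CG_0\supset\CG_1\supset\cdots$ with $\CI\CG_i\subset\CG_{i+1}$. Put $\CV_i=\CG_i/\CI\CG_i$, and let $\varphi_i\colon\CV_i\to\CO_D$ be induced by $\CG_i\subset\CG_0\to\CO_\FX$. We require that $(\CV_i,\varphi_i)$ satisfy the hypotheses of Proposition \ref{reider} with $j=j_0+i$. This holds for $i=0$.

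Given $\CG_i$, let $\CF_i\subset\CV_i$ and $G_i$ be the subsheaf and the null divisor supplied by the proposition. Put $\CQ_i=\CV_i/\CF_i$, and let $\CG_{i+1}$ be the inverse image of $\CF_i$ in $\CG_i$. Since $\CI\CG_i/\CI\CG_{i+1}=\CQ_i\otimes N^{-1}$, there is an exact sequence
\begin{equation}\label{flip}
0\longrightarrow\CQ_i\otimes N^{-1}\longrightarrow\CV_{i+1}\longrightarrow\CF_i\longrightarrow0.
\end{equation}
Thus $\CV_{i+1}$ is torsion free, $c_1(\CV_{i+1})=c_1(\CV_i)-N$, and
\[
c_2(\CV_{i+1})H^{d-2}=c_2(\CV_i)H^{d-2}+N\cdot G_i=0.
\]
The map $\varphi_{i+1}$ is the composite $\CV_{i+1}\to\CF_i\to\CO_D$. Its image has the null divisor $G_i$, and the construction continues.

\emph{Step 2. Stabilization.} As $\varphi_{i+1}$ is injective on $\CF_{i+1}$, so is the map $\CF_{i+1}\to\CF_i$. Hence $G_i\le G_{i+1}$. By Lemma \ref{null}, the sequence $G_i$ is eventually constant. From \eqref{flip} we obtain
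\[
0\longrightarrow\CQ_i\otimes N^{-1}\longrightarrow\CQ_{i+1}\longrightarrow\CF_i/\CF_{i+1}\longrightarrow0.
\]
For large $i$ the last term is supported in codimension at least two. The torsion free sheaves $\CQ_i\otimes N^i$ then form an increasing chain inside their common double dual, and this chain is stationary. So there is an integer $e$ such that $\CF_{i+1}\to\CF_i$ is bijective for all $i\ge e$. In other words,
\[
\CG_{i+1}=\CG_{i+2}+\CI\CG_i\qquad(i\ge e).
\]
Using $\CI\CG_{i+1}\subset\CG_{i+2}$ and induction on $m$, we deduce that
\begin{equation}\label{adic}
\CG_{e+m}=\CG_{e+m+1}+\CI^m\CG_e\qquad(m\ge1).
\end{equation}

\emph{Step 3. The limit.} Put $\CP_m=\CG_e/\CG_{e+m}$. By \eqref{adic} we have $\CP_{m+1}/\CI^m\CP_{m+1}=\CP_m$. The inverse limit $\CP$ is therefore a coherent quotient of $\CG_e$ with $\CP/\CI^m\CP=\CP_m$ \cite[I, (10.11.3)]{EGA}. Let $\CF$ be the kernel of $\CG_e\to\CP$. It is coherent and lies in every $\CG_i$. Since $\CP/\CI\CP=\CQ_e$, its image in $\CV_e$ is $\CF_e$.

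The local ring of $\FX$ at the generic point of $D$ is a discrete valuation ring. At that point $\CG_i\to\CO_\FX$ is surjective and $\CG_0/\CG_i$ has length $i$, so $\CG_i\cap\CK=\CI^i\CK$ there. Hence $\CF\cap\CK$ vanishes at that point. By \ref{conv} it vanishes everywhere.

Thus $\CF$ maps isomorphically onto an ideal $\CJ\subset\CO_\FX$ with $\CJ\CO_D=\varphi_e(\CF_e)$. The double dual of $\CJ$ is an invertible ideal $\CO_\FX(-\FE)$ containing $\CJ$. So $\FE$ does not contain $D$, and $\FE|_D\le G_e$. In particular $\FE$ is null. Because $\CG_0$ is locally free, the inclusion $\CJ\cong\CF\subset\CG_0$ extends to the double dual. This is the required lifting.
\end{proof}

For a coherent sheaf $\CF$ on $\FX$, put
\[
\overline{\h}{}^1(\CF)=\Img\Bigl(\h^1(\FX,\CF)\longrightarrow\varinjlim_{\FE}\h^1(\FX,\CF(\FE))\Bigr),
\]
where $\FE$ runs over the null formal divisors.

\begin{cor}\label{finite}
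For every invertible sheaf $\CA$, the space $\overline{\h}{}^1(\CA)$ has finite dimension.
\end{cor}

\begin{proof}
By Theorem \ref{splitting} it is a quotient of the cokernel of the map $\h^1(\FX,\CA(-j_0D))\to\h^1(\FX,\CA)$. This cokernel embeds in $\h^1(\FX,\CA/\CI^{j_0}\CA)$, which is the cohomology of a coherent sheaf on a proper scheme.
\end{proof}

\chapter{Algebraization theorems}

We now produce sections with poles along $D$. There are infinitely many possible pole orders, whereas by Corollary \ref{finite} the obstructions fill a space of finite dimension. The main theorem follows from this and the criterion of Chapter 2. The last section shows the limits of the hypotheses.

\section{Lifting of sections}

We keep the notation of \ref{setting}. We say that $\FX$ is \emph{polarized} by $\CH$ if $\CH$ is an invertible sheaf on $\FX$ whose restriction to $D$ is the ample sheaf $H$.

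\begin{propo}\label{lifting}
Assume \eqref{positive}, and let $\FX$ be polarized by $\CH$. Suppose that $N\cong P(Z)$, where $P$ is nef and $Z$ is an effective divisor, possibly zero. Choose $a>0$ such that, for all $j\ge0$, the sheaf $H^a\otimes P^j$ is very ample and has vanishing $\h^1$. Then, for every sufficiently large $j$, there are a null formal divisor $\FE$ and a linear system
\[
W\subset\h^0\bigl(\FX,\CH^a(jD+\FE)\bigr)
\]
that is immersive at every point of $D\setminus(Z\cup\Sigma)$ and defines an immersion of this variety.
\end{propo}

An integer $a$ as in the statement exists by Fujita's vanishing theorem and Castelnuovo--Mumford regularity \cite[Theorem 1.4.35 and \S1.8]{Laz}. It depends only on $D$ and $H$.

\begin{proof}
Let $\CJ\subset\CO_\FX$ be the ideal of the subscheme $Z\subset D$, and put $\CM_j=\CJ^j(jD)$. Locally $\CJ=(x,z)$, where $x$ is an equation of $D$ and $z$ is not a zero divisor modulo $x$. Hence $\CJ^j\cap(x)=x\CJ^{j-1}$. Put $\CA=\CH^a$. For $j\ge1$ we obtain exact sequences
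\begin{equation}\label{tower}
0\longrightarrow\CA\otimes\CM_{j-1}\longrightarrow\CA\otimes\CM_j\longrightarrow H^a\otimes P^j\longrightarrow0.
\end{equation}
By the choice of $a$, the first arrow is surjective on $\h^1$. The maps
\[
\overline{\h}{}^1(\CA)\longrightarrow\overline{\h}{}^1(\CA\otimes\CM_1)\longrightarrow\overline{\h}{}^1(\CA\otimes\CM_2)\longrightarrow\cdots
\]
are therefore surjective. By Corollary \ref{finite}, all but finitely many of them are bijective.

Let $j$ be large, and let $\sigma\in\h^0(D,H^a\otimes P^j)$. The coboundary of $\sigma$ for \eqref{tower} maps to zero in $\h^1(\FX,\CA\otimes\CM_j)$. It is thus already zero in $\overline{\h}{}^1(\CA\otimes\CM_{j-1})$. So there is a null formal divisor $\FE$ such that the product of $\sigma$ with the canonical section of $\CO_D(\FE|_D)$ lifts to a global section of $\CA\otimes\CM_j(\FE)$.

Choose a single $\FE$ that works for a basis of $\h^0(D,H^a\otimes P^j)$ and for a basis of $\h^0(D,H^a\otimes P^{j-1})$. Let $W$ be spanned by the liftings, viewed as sections of $\CA(jD+\FE)$.

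Outside $Z$ we have $\CM_j=\CO_\FX(jD)$, and outside $\Sigma$ the divisor $\FE$ is trivial. On $D\setminus(Z\cup\Sigma)$, the liftings of the first basis thus restrict to a very ample system. The liftings of the second basis vanish on $D$, and they generate $\CA((j-1)D+\FE)$ at each point of this open set. They supply the differential in the normal direction.
\end{proof}

\section{The main theorem}

\begin{thm}\label{main}
Let $\FX$ be a polarized smooth formal scheme of dimension $n\ge3$ whose reduction is a smooth projective Cartier divisor $D$. Suppose that the normal bundle has the form $N=P\otimes M$, with $P$ nef and $M$ mobile, and that $N^2H^{n-3}>0$. Then:
\begin{enumerate}
\item The field $K(\FX)$ has transcendence degree $n$.
\item The open formal subscheme $\FX\setminus\Sigma$ is algebraizable. In particular, $\FX$ is algebraizable if $NEH^{n-3}>0$ for every prime divisor $E\subset D$.
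\item If $N$ is nef, then $\FX\setminus\Sigma$ is the completion of a smooth quasi-projective variety. If moreover $\Sigma$ is empty, then $\FX$ is the completion of a smooth projective variety.
\end{enumerate}
\end{thm}

\begin{proof}
For each prime divisor $E\subset D$, some member of $|M|$ does not contain $E$. Hence $N\cdot E\ge0$, and \eqref{positive} holds.

Choose $Z_1,Z_2\in|M|$ without common component. Apply Proposition \ref{lifting} to both, with the same $a$ and $j$. After multiplying by canonical sections, we may also use the same $\FE$. The sum $W$ of the two linear systems is immersive outside $\Sigma\cup(Z_1\cap Z_2)$. The quotients of its elements therefore include $n$ functions with independent differentials. Together with Lemma \ref{growth}, this proves (1).

By the same lemma $W$ is algebraic, and restriction to $\FX\setminus\Sigma$ does not change $R(W)$. By Lemma \ref{codim}, this restriction is immersive in codimension one. So (2) follows from Theorem \ref{criterion}.

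If $N$ is nef, apply Proposition \ref{lifting} with $P=N$ and $Z=0$. Then (3) follows from Corollary \ref{quasiproj}.
\end{proof}

\begin{cor}\label{nef}
Let $D$ be a smooth projective variety of dimension $d\ge3$, with an ample sheaf $H$. Let $N$ be a nef invertible sheaf with $N^3H^{d-3}>0$. Then every smooth formal scheme with reduction $D$ and normal bundle $N$ has $d+1$ algebraically independent meromorphic functions. If $N$ is not numerically trivial on any prime divisor of $D$, every such formal scheme is the completion of a smooth projective variety.
\end{cor}

\begin{proof}
The Kawamata--Viehweg theorem says that $\h^i(D,L^{-1})=0$ when $L$ is nef and $i$ is less than its numerical dimension \cite[Example 4.3.7]{Laz}. So $\h^2(D,N^{-j})=0$ for all $j\ge1$. This group contains the obstruction to extending an invertible sheaf from $jD$ to $(j+1)D$. Hence $H$ extends to the formal scheme.

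For large $c$ the class $cH-N$ is ample, so $c\,N^2H^{d-2}\ge N^3H^{d-3}>0$. A nef class of degree zero on a prime divisor is numerically trivial there. Theorem \ref{main} now gives both assertions.
\end{proof}

\section{Examples}

\begin{ex}\label{exone}
The condition $N^2H^{n-3}>0$ is needed. Let $k=\mathbb C$. By \cite{FL}, there is a smooth formal surface $\FS$ along a smooth rational curve $C$, with $C^2>0$, that carries no formal foliation. In particular $K(\FS)=\mathbb C$.

The product $\FX=\FS\times\PP^{n-2}$ is polarized by $\CO(C)\boxtimes\CO(1)$. Its normal bundle is generated by global sections and is not numerically trivial, but its square is zero. Every meromorphic function on $\FX$ is constant along $\FS$. So $K(\FX)$ has transcendence degree $n-2$.
\end{ex}

\begin{ex}\label{exarc}
The set $\Sigma$ has to be removed, even when $N$ is nef and big. Let $n\ge3$, and let $z_1,\dots,z_n$ be affine coordinates on $\PP^n$. Complete $\PP^n$ along the hyperplane $z_1=0$, and let $\FX$ be the blow-up of the formal arc
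\[
z_2=\exp(z_1)-1,\qquad z_3=\dots=z_n=0.
\]
Denote the exceptional divisor by $\FE$. The reduction $D$ is the blow-up of $\PP^{n-1}$ at a point, and $N$ is the pull-back of $\CO(1)$. The sheaf $\CO(2)(-\FE)$ is a polarization, and $\FE$ is null.

Suppose that $\FX$ were the completion of a smooth Deligne--Mumford stack $X$, which we may take connected. The rational functions on $X$ form a subfield of $K(\FX)$ of transcendence degree $n$. By Lemma \ref{growth}, the $z_i$ are algebraic over this subfield. At a closed point of $\FE$ they are therefore algebraic power series. So they are regular functions on an \'etale chart of $X$ at that point.

Their Jacobian determinant vanishes exactly on $\FE$ in the complete local ring. Hence $\FE$ is a formal branch of an algebraic prime divisor of the chart. On this divisor $dz_1\wedge dz_2=0$, so the restrictions of $z_1$ and $z_2$ are algebraically dependent. This contradicts the transcendence of the exponential series.
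\end{ex}

\begin{ques}
Is the polarization needed in Theorem \ref{main} when $N$ is nef of numerical dimension two? Does the theorem hold if only a power of $N$ is mobile? The sequences \eqref{tower} use a section of $M$ itself.
\end{ques}

\begin{ques}
Let the reduction of $\FX$ be a smooth projective variety whose normal bundle is ample, of rank less than its dimension. Is $\FX$ algebraizable? This is the range not reached by the examples of \cite{FLP}. Theorem \ref{criterion} applies in this setting. Proposition \ref{lifting} has no evident analogue, because a function cannot have poles only in codimension two or more.
\end{ques}

\backmatter
\end{document}
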